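# The scaled nerve in all dimensions, and Verity's coherence conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lurie proved that the scaled nerve is a Quillen equivalence between two models of $(\infty,2)$-categories. We prove the corresponding theorem for $(\infty,n)$-categories for all $1\le n\le\infty$, and more generally over every cartesian localization of Verity's complicial model structure. This settles the coherence conjecture stated by Verity in 2006. It also gives a short new proof that saturated $n$-trivial complicial sets model $(\infty,n)$-categories for finite $n$.

## 1. Introduction

### Previous results

The main result of [L, Theorem 4.2.7] is that the scaled nerve is a right Quillen equivalence from categories enriched in marked simplicial sets to scaled simplicial sets. Gagna, Harpaz and Lanari [GHL] identified the fibrant scaled simplicial sets and compared them with saturated $2$-trivial complicial sets.

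In higher dimensions, Verity [V2] defined a nerve for categories enriched in weak complicial sets and proved that it is a weak complicial set. He stated the following informal coherence conjecture as a goal for later work:

> Every weak complicial set satisfying certain mild equivalence repletion conditions on its thin simplices is homotopy equivalent to the nerve of some complicial Gray-category whose homsets also satisfy that condition.

Loubaton [Lo] proved that saturated $n$-trivial complicial sets model $(\infty,n)$-categories; see also [ORW] for $n=\infty$. Combined with rectification theorems, this gives an abstract equivalence between $(n+1)$-complicial sets and categories enriched in $n$-complicial sets. That comparison passes through Segal precategories, not through the nerve. Coherent nerves with other targets were studied by Gindi [G] and by Moser, Rasekh and Rovelli [MRR]. To my knowledge, the nerve with values in scaled or complicial sets was known to be an equivalence only for $(\infty,1)$- and $(\infty,2)$-categories.

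### New results

We say *complicial set* for Verity's *weak complicial set*. Call a complicial set *replete* if it satisfies the saturation condition for edges. A *scaled set* is a simplicial set with thin simplices specified in every dimension $\ge2$. Write $X^{sc}$ for the scaled set underlying a stratified set $X$, and $H_X(x,y)$ for its right mapping object.

Section 3 defines an adjunction $\mathfrak C\dashv N$ between the category $\mathrm{Sc}$ of scaled sets and categories enriched in stratified sets. An enriched category is *locally fibrant* if its homs are complicial sets. For such $\mathcal C$, let $N^\natural\mathcal C$ be $N\mathcal C$ with the equivalences as thin edges. Up to orientation conventions this is Verity's nerve (Remark 3.4).

**Theorem A.**

1. If $\mathcal C$ is locally fibrant, then $N^\natural\mathcal C$ is a replete complicial set, and there are natural homotopy equivalences $\mathcal C(x,y)\to H_{N\mathcal C}(x,y)$.
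2. For every complicial set $X$ there is a weak equivalence $\mathfrak CX^{sc}(x,y)\to H_X(x,y)$.
3. A complicial set $X$ is homotopy equivalent to $N^\natural\mathcal C$ for some locally fibrant $\mathcal C$ if and only if it is replete.
4. In that case, $X$ is saturated if and only if the homs of $\mathcal C$ are saturated, and $X$ is $(n+1)$-trivial if and only if they are $n$-trivial.

That $N^\natural\mathcal C$ is complicial is Verity's theorem, which we reprove in a relative form. Parts 3 and 4 prove his conjecture, with saturation as the repletion condition.

**Theorem B.** Let $\mathcal V$ be a cartesian model structure obtained from Verity's by left Bousfield localization at a set of maps. There is a localization $\mathcal V^+$ of Verity's model structure whose fibrant objects are the replete complicial sets $X$ with every $H_X(x,y)$ fibrant in $\mathcal V$. Moreover:

1. $\mathrm{Sc}$ has a left proper combinatorial model structure $\mathrm{Sc}_{\mathcal V}$. Its cofibrations are the monomorphisms, and its weak equivalences are the maps that $\mathfrak C$ sends to weak equivalences of $\mathcal V$-categories. Its fibrant objects are the $X^{sc}$ with $X$ fibrant in $\mathcal V^+$.
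2. Both of the following functors are left Quillen equivalences:
$$\mathcal V^+\xleftarrow{\ \text{inclusion}\ }\mathrm{Sc}_{\mathcal V}\xrightarrow{\ \mathfrak C\ }\mathrm{Cat}_{\mathcal V}.$$
3. If $\mathcal V=\mathrm{Strat}_n$ is the model structure for saturated $n$-trivial complicial sets, $0\le n\le\infty$, then $\mathcal V^+=\mathrm{Strat}_{n+1}$.

For $n=1$, the nerve of a fibrant $\mathcal V$-category is Lurie's scaled nerve with all simplices of dimension $\ge3$ thin. Thus Theorem B extends [L, Theorem 4.2.7] and the comparison of [GHL] to every dimension. We do not treat Lurie's straightening and subdivision functors.

The proofs use neither [Lo] nor any earlier comparison of models. The main new ingredient is an explicit inner anodyne extension (Proposition 5.2), built from the necklaces of Dugger and Spivak [DS]. It was suggested by Adams's families of paths in a simplex [A].

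## 2. Background

### Definitions

A *stratified set* is a simplicial set with a set of *thin* simplices of positive dimension that contains the degenerate ones. These form the category $\mathrm{Strat}$. We identify $\mathrm{Sc}$ with the full subcategory in which all thin edges are degenerate. The inclusion has right adjoint $(-)^{sc}$.

An inclusion is *regular* if it reflects thinness, and *entire* if it is bijective on simplices. In $\Delta^m$ only degenerate simplices are thin. In $\Delta^m_t$ the top simplex is thin as well. In $K^\sharp$ all simplices of positive dimension are thin. A simplex $a\star b$ of a join is thin if $a$ or $b$ is.

An $m$-simplex is *$k$-admissible* if all its faces containing $\{k-1,k,k+1\}\cap[m]$ are thin. Let $\Delta^k[m]$ be the universal such simplex, and $\Lambda^k[m]$ its regular $k$-th horn. Let $\Delta^k[m]'$ have in addition the faces $d_{k\pm1}$ thin (those that exist), and let $\Delta^k[m]''$ have $d_k$ thin as well. The *elementary anodyne extensions* are

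- the horns $\Lambda^k[m]\to\Delta^k[m]$, for $m\ge1$;
- the thinness extensions $\Delta^k[m]'\to\Delta^k[m]''$, for $m\ge2$.

Transfinite composites of their pushouts are *anodyne*. A *complicial set* is a stratified set with the extension property for these maps.

Let $E$ be $\Delta^3$ with the faces containing $\{0,2\}$ or $\{1,3\}$ made thin. A complicial set is

- *replete* if it has the extension property for $E\to E^\sharp$;
- *saturated* if it has it for $E\star\Delta^l\to E^\sharp\star\Delta^l$ for all $l\ge-1$;
- *$n$-trivial* if all simplices of dimension $>n$ are thin.

Forming the join on the other side gives the same notion of saturation [OR, §1.2], [RV, Appendix D].

### Quoted results

**(F1)** [V1, §6] $\mathrm{Strat}$ has a combinatorial cartesian model structure. Its cofibrations are the monomorphisms and its fibrant objects are the complicial sets. A map between complicial sets is a fibration exactly when it has the right lifting property for the elementary anodyne extensions. Unqualified homotopical terms refer to this structure.

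**(F2)** [OR] For $0\le n\le\infty$ there is a cartesian model structure $\mathrm{Strat}_n$ with the same cofibrations, whose fibrant objects are the saturated $n$-trivial complicial sets.

**(F3)** [HTT, A.3.2.4 and A.3.2.24], [La] Let $\mathcal V$ be as in Theorem B. Write $[1]_K$ for the enriched category freely generated by a hom $K$ from $0$ to $1$, and $h\mathcal C$ for the homotopy category of $\mathcal C$. Then $\mathrm{Cat}_{\mathcal V}$ has a model structure with these properties.

- Cofibrations are generated by $\emptyset\to *$ and the maps $[1]_K\to[1]_L$ for $K\subset L$.
- Weak equivalences are the functors that are weak equivalences on homs and essentially surjective on homotopy categories.
- Fibrant objects are the categories with fibrant homs.
- Fibrations between fibrant objects are the functors that are fibrations on homs and isofibrations on homotopy categories.

This requires weak equivalences in $\mathcal V$ to be closed under filtered colimits. That holds in every localization of (F1), because the generating cofibrations have finitely presentable sources and targets.

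**(F4)** [JT, §7] A cofibration is trivial if it lifts against all fibrations between fibrant objects. Hence an adjunction is Quillen if the left adjoint preserves cofibrations and the right adjoint preserves fibrations between fibrant objects.

### Elementary consequences

**(a)** The functor $(-)^\sharp$ preserves products and sends horn inclusions to anodyne maps. It therefore makes $\mathrm{Strat}$ a simplicial model category.

**(b)** A weak equivalence between complicial sets reflects thinness. Indeed, it factors as a split monomorphism followed by a trivial fibration. So repleteness, saturation and $n$-triviality are invariant under homotopy equivalence.

**(c)** A complicial set is local for an entire inclusion exactly when it has the extension property for it. Indeed, the restriction map of mapping spaces is an injective Kan fibration.

**(d)** Let $J$ be the nerve of the free isomorphism, with all simplices of dimension $\ge2$ thin. By (a), each thin edge of a complicial set extends to $J^\sharp$. The map $J\to J^\sharp$ is a pushout of $E\to E^\sharp$. So an edge of a replete complicial set is thin exactly when it extends to $J$.

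The next lemma is the stratified form of a standard device; compare [M].

**Lemma 2.1.** Let $A\subset B$ be regular. Suppose the nondegenerate simplices of $B$ outside $A$ are partitioned into pairs $(\tau,d_k\tau)$, with $k$ depending on $\tau$. Suppose each pair has a rank in a well-ordered set, and:

1. $\tau$ is $k$-admissible;
2. if $d_k\tau$ is thin, then so are $d_{k\pm1}\tau$;
3. for $j\ne k$, the face $d_j\tau$ lies in $A$ or is a possibly trivial degeneracy of a member of a pair of smaller rank.

Then $A\subset B$ is anodyne.

*Proof.* Adjoin the pairs in order of rank. By 3, when $\tau$ is reached its $k$-th horn is present, while $\tau$ and $d_k\tau$ are not. By 1 they can be attached by a horn extension. If $d_k\tau$ is thin in $B$, then by 2 a thinness extension makes it thin. ∎

We call $\tau$ the *upper* and $d_k\tau$ the *lower* member of its pair.

### Mapping objects

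Write $\top$ for a cone point, and put $\Sigma K=(K\star\top)\sqcup_K\Delta^0$. This is a scaled set with two vertices, $0$ and $1=\top$. As a functor to bipointed stratified sets, $\Sigma$ has a right adjoint $(X,x,y)\mapsto H_X(x,y)$.

Explicitly, a $q$-simplex of $H_X(x,y)$ is a $(q+1)$-simplex of $X$ that is constant at $x$ on $[q]$ and has last vertex $y$. For $q\ge1$ it is thin when it is thin in $X$.

The functor $\Sigma$ preserves monomorphisms. It sends the elementary anodyne extension with indices $(m,k)$ to a pushout of the one with indices $(m+1,k)$, since the faces not containing $\top$ are collapsed. By (F4), $\Sigma\dashv H$ is a Quillen adjunction.

## 3. The nerve

### Necklaces and witnesses

A *necklace* is a finite nonempty linearly ordered set $T$ with a set of *joints* containing $\min T$ and $\max T$. Its *beads* are the closed intervals between consecutive joints. We regard $T$ as the simplicial set of sequences $v_0\le\dots\le v_r$ with no joint strictly between $v_0$ and $v_r$.

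A *path* from $a$ to $b$ in $T$ is a subset with minimum $a$ and maximum $b$ that contains all joints between them. A *flag* is a chain $F=(F_0\subseteq\dots\subseteq F_q)$ of paths from $a$ to $b$.

Let $\mathfrak C_0$ be the usual rigidification of simplicial sets. We use the following description from [DS, §§3–4].

- The simplices of $\mathfrak C_0T(a,b)$ are the flags. Composition is union, and maps of necklaces act by direct image.
- $\mathfrak C_0X(x,y)$ is the colimit of $\mathfrak C_0T(\min T,\max T)$ over the necklaces $u:T\to X$ from $x$ to $y$.

Write $S^{<t}$ for the largest element of $S$ smaller than $t$. The *witnesses* of a flag $F$ are the $(q+1)$-simplices
$$w_t(F)=(F_0^{<t},\dots,F_q^{<t},t),\qquad t\in F_q,\quad t>\min F_q,$$
of $T$. Let $W(F)$ be the set of them.

**Lemma 3.1.** For a simplicial map $f:T\to T'$ of necklaces, $fW(F)$ and $W(fF)$ have the same nondegenerate elements.

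*Proof.* If $f(F_q^{<t})=f(t)$, then $fw_t(F)$ is degenerate. Otherwise $t$ is the least element of $F_q$ over $f(t)$, and $fw_t(F)=w_{f(t)}(fF)$. Every nonminimal element of $fF_q$ arises in this way. ∎

For a scaled set $X$, let $\bar{\mathfrak C}X$ be $\mathfrak C_0X$ with the following stratification:

> A simplex of positive dimension represented by $(u,F)$ is thin if $u$ sends every witness of $F$ to a thin simplex.

This is well defined by Lemma 3.1. Degenerate flags have only degenerate witnesses. The witnesses of a composite are those of its factors. So $\bar{\mathfrak C}X$ is enriched in $(\mathrm{Strat},\times)$, functorially in $X$.

For $m\ge1$ put $\square_m=\mathfrak C_0\Delta^m(0,m)$, a cube of dimension $m-1$. Let $\iota_m$ be the flag
$$\{0,m\}\subset\{0,1,m\}\subset\dots\subset[m].$$
Its only nondegenerate witness is $(0,\dots,m)$, and no other flag has this witness.

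**Definition.** The $m$-simplices of $N\mathcal C$ are the enriched functors $\bar{\mathfrak C}\Delta^m\to\mathcal C$. For $m\ge2$, such a simplex is thin if it sends $\iota_m$ to a thin simplex. Equivalently, it extends to $\bar{\mathfrak C}\Delta^m_t$.

The functor $N$ has a left adjoint $\mathfrak C$, which agrees with $\bar{\mathfrak C}$ on $\Delta^m$ and $\Delta^m_t$. There is a natural functor $\mathfrak CX\to\bar{\mathfrak C}X$ whose underlying simplicial functor is the identity of $\mathfrak C_0X$.

Call a flag of $\square_m$ *interior* if $F_0=\{0,m\}$ and $F_q=[m]$. The other flags form the boundary $\partial\square_m$. A thin boundary flag is a composite of thin flags from proper faces of $\Delta^m$. Hence $\mathfrak C\partial\Delta^m\to\mathfrak C\Delta^m$ is a pushout of $[1]_{\partial\square_m}\to[1]_{\square_m}$, and passing to $\Delta^m_t$ only makes $\iota_m$ thin. In particular, $\mathfrak C$ sends monomorphisms to cofibrations.

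### A pairing on the cube

Related filtrations of cubes appear in [V2] and [DKM].

The *blocks* of a flag are $B_j=F_j\setminus F_{j-1}$. Say $F$ has a *descent at $j$*, where $0<j<q$, if every element of $B_j$ exceeds every element of $B_{j+1}$. In that case, for each $t$, either $F_{j-1}^{<t}=F_j^{<t}$ or $F_j^{<t}=F_{j+1}^{<t}$. This gives:

**(D)** If $F$ has a descent at $j$, then every face containing $j-1,j,j+1$ has a descent and has only degenerate witnesses. Every nondegenerate witness of $d_{j-1}F$ or $d_{j+1}F$ is a witness of $d_jF$.

**Lemma 3.2.** The nondegenerate interior flags of $\square_m$ other than $\iota_m$ can be partitioned into ranked pairs $(G,d_kG)$ such that $G$ has a descent at $k$, and each $d_jG$ with $j\ne k$ lies in $\partial\square_m$ or in a pair of smaller rank.

*Proof.* Nondegenerate interior flags are ordered partitions $(B_1|\cdots|B_q)$ of $\{1,\dots,m-1\}$. For a flag other than $\iota_m$, let $e$ be least with $B_e\ne\{e\}$. Then $e$ is the least element of $B_e\cup\dots\cup B_q$. Let $B_l$ be the block containing it.

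Call the flag upper if $B_l=\{e\}$. Then $l>e$, and there is a descent at $l-1$. Pair the flag with its face $d_{l-1}$, which merges $B_{l-1}$ and $B_l$. The inverse operation splits the block $B$ containing $e$ into $(B\setminus\{e\}\mid\{e\})$.

Give the pair the lexicographic rank $(e,q,q-l)$ of its upper member $G$. The other faces $d_jG$ are as follows.

- For $j=0$ or $j=q$, the face lies in the boundary.
- For $0<j<e$, it has smaller $e$.
- For $e\le j<q$ with $j\ne l-1,l$, it is upper, with the same $e$ and smaller $q$.
- For $j=l<q$, it is lower, in a pair of rank $(e,q,q-l-1)$. ∎

By (D), these pairs satisfy conditions 1 and 2 of Lemma 2.1 for the stratification of $\square_m$ coming from any scaling of $\Delta^m$.

**Lemma 3.3.** Let $X$ be scaled, $\mathcal C$ locally fibrant, and $\phi:\mathfrak C_0X\to\mathcal C$ a simplicial functor. Suppose that for each simplex $z:\Delta^m\to X$:

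- $\phi z$ sends flags with a descent to thin simplices;
- $\phi z(\iota_m)$ is thin if $z$ is thin and $m\ge2$.

Then $\phi$ is an enriched functor $\bar{\mathfrak C}X\to\mathcal C$. Consequently $\mathfrak CX\to\bar{\mathfrak C}X$ is a trivial cofibration.

*Proof.* Cut a flag at the elements of $F_0$, and discard the vertices outside $F_q$. This writes any thin simplex of $\bar{\mathfrak C}X$ as a composite of thin simplices $zF$, with $F$ interior in some $\square_m$. For a boundary flag of $\square_m$, the factors come from smaller cubes.

We show that $\phi zF$ is thin by induction on $m$, and then on rank. This is immediate if $F$ is degenerate, upper, or equal to $\iota_m$. Otherwise $F=d_kG$ is lower, and $\phi zG$ is $k$-admissible by hypothesis. By (D), the simplices $zd_{k\pm1}G$ are thin, so their images under $\phi$ are thin by induction. A thinness extension in the hom of $\mathcal C$ shows that $\phi zF$ is thin.

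Every enriched functor $\mathfrak CX\to\mathcal C$ satisfies the hypotheses. The map $\mathfrak CX\to\bar{\mathfrak C}X$ only adds thin simplices, so it is a cofibration and an epimorphism. It therefore lifts against all maps between fibrant objects, and (F4) applies. ∎

**Remark 3.4.** Verity stratifies the cubes as lax Gray powers of $\Delta^1$ and closes under composition. In our orientation, a flag is thin in the Gray power when there is no sequence $v_1<\dots<v_q$ with $v_i\in B_i$. A descent excludes such a sequence, and a nondegenerate witness supplies one. So his stratification contains the flags with a descent and is contained in ours. By Lemma 3.3, the two give the same nerve on locally fibrant categories. Changes of orientation are implemented by taking opposites and do not affect the theorems.

### Mapping objects of a nerve

We have $\mathfrak C\Sigma K=[1]_{QK}$, where $QK=\mathfrak C\Sigma K(0,1)$. The functor $Q$ preserves colimits and monomorphisms. Its right adjoint sends $\mathcal C(x,y)$ to $H_{N\mathcal C}(x,y)$.

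Let $u:T\to\Sigma K$ be a necklace from $0$ to $1$, and let $b$ be its least vertex over $1$. The bead containing $b$ and its predecessor maps to the join of a simplex $\kappa$ of $K$ with copies of $\top$. Define
$$\pi(u,F)=\kappa(F_0^{<b},\dots,F_q^{<b}).$$
Then $\pi(u,F)\star\top=u\,w_t(F)$, where $t$ is the least element of $F_q$ over $1$. By the proof of Lemma 3.1, this defines a natural stratified map $\pi:\bar{\mathfrak C}\Sigma K(0,1)\to K$. It restricts to $\pi:QK\to K$.

The next proposition is the analogue of the comparison in [HTT, §2.2.2].

**Proposition 3.5.** The map $\pi:QK\to K$ is a weak equivalence. Its mate $\theta:\mathcal C(x,y)\to H_{N\mathcal C}(x,y)$ is a weak equivalence for locally fibrant $\mathcal C$.

*Proof.* We use skeletal induction and the gluing lemma. Since $Q\Delta^0=\Delta^0$, it suffices to treat $K=\Delta^p$ and $K=\Delta^p_t$ with $p\ge1$, assuming the result for $\partial\Delta^p$.

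Here $QK$ is obtained from $Q\partial\Delta^p$ by attaching $\square_{p+1}$ along its boundary. Let $Q^\circ\subset QK$ omit only the nondegenerate simplex $\iota_{p+1}$. By Lemmas 2.1 and 3.2, $Q\partial\Delta^p\to Q^\circ$ is anodyne.

On the cube, $\pi$ is $S\mapsto S^{<p+1}$. It sends $\iota_{p+1}$ to the top simplex of $K$, and all other nondegenerate flags into $\partial\Delta^p$. By two-out-of-three, $Q^\circ\to\partial\Delta^p$ is a weak equivalence. The map $QK\to K$ is its pushout along $Q^\circ\subset QK$, so it is a weak equivalence by left properness.

Thus $Q$ is left Quillen. The mate of a natural weak equivalence between left Quillen functors is a weak equivalence on fibrant objects [Ho, Corollary 1.4.4]. ∎

## 4. Horn filling in nerves

Fix $m\ge2$ and $0\le k\le m$. Let $P\cong\square_{m-1}$ be the facet of $\square_m$ consisting of the paths that

- omit $k$, if $0<k<m$;
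- contain $1$, if $k=0$;
- contain $m-1$, if $k=m$.

Then $O=\mathfrak C_0\Lambda^k[m](0,m)$ is $\partial\square_m$ with the interior flags of $P$ removed.

The top simplices of $\square_m$ are the orderings of $1,\dots,m-1$. Define a sequence of top simplices $\gamma_j$ by the table, starting from the increasing ordering, and put $\delta_j=d_j\gamma_j$.

| Case | Successive values of $j$ | $\gamma_j$ |
|---|---|---|
| $0<k<m$ | $k,k+1,\dots,m-1$ | move $k$ to position $j$ |
| $k=0$ | $0$ | $\iota_m$ |
| $k=m$ | $m-2,m-3,\dots,0$ | move $m-1$ to position $j+1$ |

The first $\gamma$ is $\iota_m$. Each $\delta$ except the last is paired with the next $\gamma$ in Lemma 3.2. The last $\delta$ is the flag $\iota_{m-1}$ of $P$. No top simplex other than these neighbouring $\gamma$'s contains a given $\delta$.

**Lemma 4.1.** Stratify $\square_m$ as $\bar{\mathfrak C}(\Delta^k[m]^{sc})(0,m)$.

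1. The $\delta_j$ are exactly the flags of $\square_m$ having $[m]\setminus\{k\}$ as a witness.
2. Each $\gamma_j$ is $j$-admissible.
3. The regular inclusion $O\subset\square_m$ is anodyne.

*Proof.* (1) Suppose $w_t(F)=[m]\setminus\{k\}$. If $k<m$, then $t=m$ and the $F_i^{<m}$ list $[m-1]\setminus\{k\}$ in order. For $k=0$ this determines $F$. For $0<k<m$, the only remaining choice is whether $k$ enters together with a larger element or never enters. If $k=m$, then $t=m-1$ and $F_i^{<m-1}=i$, and the only choice is when $m-1$ enters. In each case the choices give exactly the $\delta_j$.

(2) Write $F=\gamma_j$. Let $w_t$ be a nondegenerate witness of a face containing $\{j-1,j,j+1\}\cap[m-1]$. We show that $w_t$ contains $\{k-1,k,k+1\}\cap[m]$.

Suppose $0<k<m$. Then $B_j=\{k\}$ and $k-1\in F_{j-1}$, so nondegeneracy forces $F_{j-1}^{<t}=k-1$ and $F_j^{<t}=k$. If $k+1\in F_j$, then $t=k+1$. Otherwise $j=k<m-1$ and $B_{j+1}=\{k+1\}$, which forces $F_{j+1}^{<t}=k+1$.

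If $k=0$, then $B_1=\{1\}$, so $w_t$ begins with $0,1$. If $k=m$, then $B_{j+1}=\{m-1\}$, so $w_t$ contains $m-1$ and $t=m$.

(3) Removing all $\gamma_j$ and $\delta_j$ from $\square_m$ leaves a subcomplex. Its nondegenerate simplices outside $O$ form a union of pairs from Lemma 3.2, for $P$ and for $\square_m$. By Lemma 2.1, with the pairs of $P$ ranked first, it is an anodyne extension of $O$.

Now attach the pairs $(\gamma_j,\delta_j)$ in the order of the table. These are horn extensions, because $\gamma_j$ is $j$-admissible by (2) and $\delta_j$ is not thin by (1). ∎

**Proposition 4.2.** If $\mathcal C\to\mathcal D$ is a fibration between locally fibrant categories, then $N^\natural\mathcal C\to N^\natural\mathcal D$ has the right lifting property for the elementary anodyne extensions. Moreover, $N^\natural\mathcal C$ is replete.

*Proof.* **Low dimensions.** For a $1$-dimensional horn, first lift the given equivalence up to a thin edge, using the isofibration $h\mathcal C\to h\mathcal D$. Then lift that thin edge, using the fibration on homs.

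Thin $2$-simplices give commutative triangles in $h\mathcal C$. So the $2$-dimensional thinness extensions and repleteness follow from the two-out-of-three and two-out-of-six properties of isomorphisms.

In the remaining cases, Lemma 3.3 lets us use $\bar{\mathfrak C}$ in place of $\mathfrak C$. Write $x_i$ for the image in $\mathcal C$ of the vertex $i$.

**Inner horns.** The only hom to be extended is the one from $0$ to $m$, and Lemma 4.1(3) provides the extension.

**Outer horns with $m\ge2$.** Suppose $k=0$, and let $f:x_0\to x_1$ be the given equivalence. We must extend the homs from $1$ to $m$ and from $0$ to $m$, compatibly with composition with $f$. Consider the Kan complexes of solutions, over the given maps to $\mathcal D$, of three lifting problems:

- $L$, for $O\subset\square_m$ with values in $\mathcal C(x_0,x_m)$;
- $L_0$, for $\partial P\subset P$ with values in $\mathcal C(x_0,x_m)$;
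- $L_1$, for $\partial\square_{m-1}\subset\square_{m-1}$ with values in $\mathcal C(x_1,x_m)$.

The isomorphism $\square_{m-1}\cong P$ respects thinness, because the one additional witness of a flag of positive dimension is degenerate. Composition with $f$ is a homotopy equivalence on homs in both $\mathcal C$ and $\mathcal D$. It therefore induces a homotopy equivalence $L_1\to L_0$.

Restriction $L\to L_0$ is a Kan fibration, and $L$ is nonempty by Lemma 4.1(3). So some vertex of $L$ restricts to the image of a vertex of $L_1$. These two vertices give the required lift. For $k=m$, use the same argument with composition with $x_{m-1}\to x_m$.

**Thinness extensions with $m\ge3$.** In $\Delta^k[m]'$, every facet except $[m]\setminus\{k\}$ is thin. By Lemma 4.1(1), all $(m-2)$-dimensional flags of $\square_m$ other than the $\delta_j$ have thin images in $\mathcal C(x_0,x_m)$. Apply thinness extensions successively to the images of the admissible simplices $\gamma_j$. This shows that every $\delta_j$ has thin image.

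The last $\delta$ is the flag $\iota_{m-1}$ of the $k$-th face, composed with an equivalence if $k=0$ or $k=m$. By (b), composition with an equivalence reflects thinness. So the $k$-th face is thin. ∎

Taking $\mathcal D$ terminal, Propositions 3.5 and 4.2 prove Theorem A(1).

## 5. The main anodyne extension

Fix a scaled set $X$ and a vertex $y$. We construct an anodyne extension $U\subset V$ with a map $U\to X$. If $X$ underlies a complicial set, extending this map over $V$ will choose coherent composites for all paths ending at $y$.

### Tails

A *tail* in a necklace $T$ is a path ending at $\max T$. Order the tails by
$$R\preceq R'\iff \min R\le\min R'\ \text{ and }\ R\cap[\min R',\max T]\subseteq R'.$$
Let $V_T$ be the nerve of this poset. For a simplex $\sigma=(R_0,\dots,R_r)$, we always write $t_i=\min R_i$.

Let $U_T\subset V_T$ be the subcomplex defined by
$$R_i\cap(t_i,t_r)=\emptyset\quad\text{for all }i,$$
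where the interval is open. For $\sigma\in U_T$, the sequence $(t_0,\dots,t_r)$ is a simplex of $T$.

All of this is functorial, by direct image, for maps of necklaces preserving the last vertex. Define
$$V=\operatorname*{colim}_{u:T\to X,\ u(\max T)=y}V_T,$$
using such maps over $X$. Let $U\subset V$ be the union of the images of the $U_T$.

For $\sigma\in V_T$, let $T_\sigma\subset T$ be the necklace with vertex set $\bigcup R_i$ and with joints $R_0$. Call a representative $(T,u,\sigma)$ *normal* if $T=T_\sigma$ and $u$ sends each bead to a nondegenerate simplex. The next lemma follows the normal form argument of [DS, §4].

**Lemma 5.1.** Each simplex of $V$ has a normal representative, unique up to unique isomorphism. The simplex is nondegenerate exactly when the tails of this representative are distinct. It lies in $U$ exactly when this representative lies in $U_T$.

*Proof.* Restrict a representative to $T_\sigma$, and apply the Eilenberg–Zilber factorization to each bead, collapsing beads on which $u$ is constant. This gives $T_\sigma\to\bar T\to X$, and the image of $\sigma$ in $V_{\bar T}$ is normal.

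A map $f:T\to T'$ in the indexing category restricts to a surjection $T_\sigma\to T'_{f\sigma}$. This sends each bead onto a bead or a joint. By uniqueness of the Eilenberg–Zilber factorization, $\sigma$ and $f\sigma$ yield the same normal representative. This proves uniqueness.

The construction commutes with degeneracy operators and preserves the condition defining $U_T$. This proves the other two claims. ∎

It follows that $p(\sigma)=u(t_0,\dots,t_r)$ gives a well-defined map $p:U\to X$.

### The map to the nerve

A simplex $\sigma=(R_0,\dots,R_r)$ of $V_T$ defines a simplicial functor $\Phi_\sigma:\mathfrak C_0\Delta^r\to\mathfrak C_0T$. On objects it is $i\mapsto t_i$, and on paths it is
$$\Phi_\sigma(C)=\Big(\bigcup_{c\in C}R_c\Big)\cap[t_{\min C},\,t_{\max C}].$$
It preserves composition because $R_a\cap[t_b,\max T]\subseteq R_b$ for $a\le b$. It is natural in $[r]$ and in $T$. For $\sigma\in U_T$ it is just $C\mapsto\{t_c:c\in C\}$.

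For $r\ge1$, put
$$W(\sigma)=\big\{(R_0^{<t},\dots,R_{r-1}^{<t},t)\ :\ t\in(R_{r-1}\cup\{t_r\})\cap(t_{r-1},t_r]\big\}.\tag{1}$$
If $\sigma$ is degenerate, so is every element of $W(\sigma)$. For each flag $C=(C_0\subseteq\dots\subseteq C_q)$ of $\Delta^r$, we claim that
$$W(\Phi_\sigma C)=\bigcup_{w\in W(C)}W(w^*\sigma).\tag{2}$$

To see this, note that the nonminimal elements of $\Phi_\sigma(C_q)$ are the elements of the sets $(R_b\cup\{t_c\})\cap(t_b,t_c]$, for consecutive $b<c$ in $C_q$. Fix such an element $t$. The tails $R_a$ with $a\ge c$ have no element below $t$, and $R_a^{<t}$ is nondecreasing in $a$ for $a\le b$. So $\Phi_\sigma(C_i)^{<t}=R_a^{<t}$ with $a=C_i^{<c}$. This proves (2).

By (2), each $u\Phi_\sigma$ is an enriched functor $\bar{\mathfrak C}\Delta^r\to\bar{\mathfrak C}X$. We obtain a simplicial map
$$\Phi:V\to N\bar{\mathfrak C}X$$
whose restriction to $U$ is $p$ followed by the canonical map $X\to N\bar{\mathfrak C}X$.

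Give $V$ the scaling pulled back along $\Phi$, and give $U$ the induced scaling. Applying (2) to $C=\iota_r$ shows:

> A simplex $(T,u,\sigma)$ of dimension $r\ge2$ is thin in $V$ exactly when $u$ sends every element of $W(\sigma)$ to a thin simplex.

The map $p$ preserves thinness. Indeed, for $\sigma\in U_T$, either $t_{r-1}=t_r$ and $p(\sigma)$ is degenerate, or $W(\sigma)=\{(t_0,\dots,t_r)\}$.

**Proposition 5.2.** The inclusion $U\subset V$ is anodyne.

*Proof.* We apply Lemma 2.1, working with normal representatives whose vertex set is $[m]$.

**The pairs.** If $R_i\ne\{m\}$, put $R_i^+=R_i\setminus\{t_i\}$ and $t_i^+=\min R_i^+$. Call an index $i<r$ *active* if $R_i\ne\{m\}$ and
$$t_i^+\le t_{i+1},\qquad t_i^+<t_r.$$

A simplex with an active index lies outside $U$. Conversely, suppose $\sigma\notin U$, and take the largest $i$ with $R_i\cap(t_i,t_r)\ne\emptyset$. Then $t_i^+<t_r$. If $t_{i+1}<t_i^+$, then $t_i^+\in R_{i+1}\cap(t_{i+1},t_r)$, contrary to maximality. So $i$ is active.

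For a nondegenerate $\sigma\notin U$, let $i$ be its least active index. Then $R_i\prec R_i^+\preceq R_{i+1}$. Call $\sigma$ upper if $R_{i+1}=R_i^+$, and lower otherwise. In the upper case $i+1<r$.

Inserting $R_i^+$ after $R_i$ turns a lower simplex into an upper one, and deleting it is the inverse operation. Both operations preserve the least active index. They also preserve $R_0$ and $\bigcup R_j$, and hence normality. This defines the pairs $(\tau,d_k\tau)$, with $k=i+1$.

Now fix an upper simplex $\tau=(R_0,\dots,R_r)$, so that $R_k=R_{k-1}^+$. Then
$$R_{k-1}^{<t}=R_k^{<t}\quad\text{whenever }t>t_k.\tag{3}$$

**Condition 1.** Consider a face containing $k-1$, $k$ and some later vertex. By (3), all elements of its set (1) are degenerate, so it is thin. In particular, $\tau$ is $k$-admissible.

**Condition 2.** If $k+1<r$, then $d_{k+1}\tau$ is thin by the preceding paragraph, and $W(d_{k-1}\tau)=W(d_k\tau)$ by (3).

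If $k+1=r$, split the range of $t$ in $W(d_k\tau)$ into $t=t_k$ and $t>t_k$. Using (3), this gives
$$W(d_k\tau)=W(d_{k+1}\tau)\cup W(d_{k-1}\tau).$$
In both cases, thinness of $d_k\tau$ implies thinness of $d_{k\pm1}\tau$.

**Condition 3.** Give a pair the lexicographic rank
$$\Big(m,\ \dim\sigma,\ \sum_l(m-t_l)\Big),$$
computed from its lower member $\sigma$. Let $j\ne k$, and suppose $d_j\tau\notin U$.

If the normal representative of $d_j\tau$ has fewer vertices, its underlying nondegenerate simplex lies in a pair of smaller rank. Otherwise, normalization leaves the subsets $R_l$ unchanged, and $d_j\tau$ is nondegenerate. If it is upper, its pair has smaller dimension. It remains to consider when it can be lower.

- Suppose $k<j<r$. The activity of the indices $\le i$ is unchanged, so $d_j\tau$ is upper.
- Suppose $j=r$. The indices below $i$ remain inactive. If $t_k<t_{r-1}$, then $i$ remains active and $d_r\tau$ is upper. If $t_k=t_{r-1}$, no index is active, contrary to $d_r\tau\notin U$.
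- Suppose $j<k$. Then $t_j<t_k$, so $\sum_l(m-t_l)$ is smaller for $d_j\tau$ than for $d_k\tau$. If $d_j\tau$ is lower, its pair therefore has smaller rank. ∎

## 6. Mapping objects of the rigidification

Let $X$ be a complicial set. Choose a weak equivalence $\epsilon:\mathfrak CX^{sc}\to\mathcal C$ with $\mathcal C$ locally fibrant. By Lemma 3.3 it extends to a weak equivalence $\bar{\mathfrak C}X^{sc}\to\mathcal C$, which we also call $\epsilon$.

By (d), the adjoint $X^{sc}\to N\mathcal C$ sends thin edges of $X$ to equivalences. So it defines a map $\eta:X\to N^\natural\mathcal C$.

**Theorem 6.1.** For all vertices $x,y$, the map $H(\eta):H_X(x,y)\to H_{N\mathcal C}(\eta x,\eta y)$ is a weak equivalence. There is also a weak equivalence $s:\bar{\mathfrak C}X^{sc}(x,y)\to H_X(x,y)$.

*Proof.* Put $A=\bar{\mathfrak C}X^{sc}(x,y)$, and form $U\subset V$ for $(X^{sc},y)$.

**Step 1: construction of $s$.** A path from $\min T$ to $\max T$ is a tail, and $\{\max T\}$ is the greatest tail. This gives a simplicial map $\lambda:A\star\top\to V$. It sends $A$ and $\top$ into $U$, and $p\lambda$ takes the constant values $x$ and $y$ on them.

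Formula (1) gives $W(\lambda(F\star\top))=W(F)$. So $\lambda(F\star\top)$ is thin whenever $F$ is. Therefore any stratified map $\rho:V\to Z$ that is constant on $\lambda A$ induces a stratified map $\rho_*:A\to H_Z$, where $H_Z$ is taken between the evident vertices.

Suppose $Z$ is complicial and two such maps $\rho,\rho'$ agree on $U$. By Proposition 5.2, they are joined by a homotopy $V\to Z^{\Delta^1_t}$ that is stationary on $U$. Since $H$ is right Quillen, it preserves path objects of fibrant objects. Hence
$$\rho|_U=\rho'|_U\quad\Longrightarrow\quad\rho_*\simeq\rho'_*.\tag{4}$$

Use Proposition 5.2 to extend $p$ to a map $\rho:V\to X$. Put $s=\rho_*:A\to H_X(x,y)$.

**Step 2: $H(\eta)\circ s$ is a weak equivalence.** The two maps $\eta\rho$ and $N(\epsilon)\Phi$ from $V$ to $N^\natural\mathcal C$ agree on $U$.

Let $\sigma=\lambda(F\star\top)$ with $F$ of dimension $q$. Let $C\subseteq[q+1]$ contain $q+1$ and some smaller element. Then
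$$\Phi_\sigma(C)=F_{C^{<q+1}}.$$
This is the formula for $\pi$, followed by $F$. So $(N(\epsilon)\Phi)_*=\theta\epsilon$.

By (4), $H(\eta)s\simeq\theta\epsilon$. The latter is a weak equivalence by Proposition 3.5.

**Step 3: $s\circ c$ is a weak equivalence for a suitable $c$.** Put $K=H_X(x,y)$, and let $e:\Sigma K\to X$ be the counit. It induces a map $c:QK\to A$. Form $U'\subset V'$ and $p':U'\to\Sigma K$ for $(\Sigma K,1)$. We construct an explicit extension $\rho_0:V'\to\Sigma K$ of $p'$.

Given $u:T\to\Sigma K$ with $u(\max T)=1$, let $b$ be the least vertex over $1$. Define
$$g(R)=\begin{cases}R^{<b}&\text{if }\min R<b,\\ b&\text{otherwise.}\end{cases}$$
The function $g$ is monotone and its values lie in a single simplex of $T$. So it gives a map $V_T\to T$.

The image under $u$ of a simplex of $T$ depends only on its vertices over $0$ and on the number of its vertices over $1$. It follows that the maps $ug$ are compatible with maps of necklaces. They define a simplicial map $\rho_0:V'\to\Sigma K$.

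The map $\rho_0$ extends $p'$. Indeed, let $\sigma\in U_T$. If $t_r<b$, both images are constant at $0$. Otherwise $R_i^{<b}=t_i$ whenever $t_i<b$, so the images again agree.

The map $\rho_0$ preserves thinness. For $r\ge2$, the simplex $\rho_0(\sigma)$ is degenerate unless $t_{r-1}<b\le t_r$. In that case it is the image under $u$ of the element of (1) indexed by the least $t\ge b$.

By the definition of $\pi$, we have $(e\rho_0)_*=\pi$. The maps $e\rho_0$ and $V'\to V\xrightarrow{\rho}X$ agree on $U'$. Applying (4) to $U'\subset V'$ and restricting to $QK$ gives $sc\simeq\pi$. So $sc$ is a weak equivalence by Proposition 3.5.

By Steps 2 and 3 and the two-out-of-six property, $c$, $s$ and $H(\eta)$ are all weak equivalences. ∎

Together with Lemma 3.3, this proves Theorem A(2).

## 7. Detecting equivalences on mapping objects

A related criterion, phrased in terms of globes, appears in [Lo, §2.4]. We derive the version we need from Proposition 5.2.

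**Proposition 7.1.** Let $f:X\to Y$ be a map of complicial sets with $X$ replete. If $f$ is surjective on vertices and induces weak equivalences on all mapping objects, then $f$ is a weak equivalence.

*Proof.* Factor $f$ by the small object argument, using the elementary anodyne extensions of dimension $\ge2$. The first factor is anodyne and bijective on vertices. The middle object is complicial, because $1$-dimensional horns have degenerate fillers. It is replete by (b).

We may therefore assume that $f$ lifts against these extensions. The maps on mapping objects are then trivial fibrations. We show that $f$ is a trivial fibration.

**A cylinder on a simplex.** Let $K=\Delta^n$ and $z:K\to X$. Extend $p$ to $\rho:V\to X$, where $V$ is formed for the vertex $z(n)$. Regard $z$ as a necklace whose only joints are $0$ and $n$. The monotone assignment
$$(j,0)\mapsto\{0,\dots,j\}\cup\{n\},\qquad (j,1)\mapsto\{j,n\}$$
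gives a simplicial map $K\times\Delta^1\to V$. Compose it with $\rho$ to get $h:K\times\Delta^1\to X$.

Both ends of the cylinder land in $U$. So $h$ is constant at $z(0)$ on $K\times\{0\}$ and equals $z$ on $K\times\{1\}$. Moreover, $h$ sends the following simplices to thin simplices:

- those with consecutive vertices $(j,0),(j,1)$ followed by a further vertex;
- those ending in $(j-1,0),(j,0),(j,1)$;
- the edge $(0,0),(0,1)$.

In the first case, every $t$ in (1) exceeds $j$, and the entries for $(j,0)$ and $(j,1)$ both equal $j$. In the second case, $0<t\le j$, and the entries for $(j-1,0)$ and $(j,0)$ both equal $t-1$. In the third case the image is degenerate.

**The cone on the cylinder.** For $L\subseteq K$ put $D(L)=(L\times\Delta^1)\star\top$. Declare a simplex of $K\times\Delta^1$ thin if its image under $h$ is thin. Declare a nondegenerate simplex containing $\top$ thin if it contains both $(j,0)$ and $(j,1)$ for some $j$.

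The top simplices of $D(K)$ are
$$\sigma_j=\big((0,0),\dots,(j,0),(j,1),\dots,(n,1),\top\big),\qquad 0\le j\le n.$$
By the list above, $\sigma_j$ is both $j$-admissible and $(j+1)$-admissible.

Write $D_a=(K\times\{a\})\star\top$ for $a=0,1$, and put $B=(K\times\Delta^1)\cup D(\partial K)$. Then
$$d_0\sigma_0=D_1,\qquad d_{j+1}\sigma_j=d_{j+1}\sigma_{j+1}\ \ (j<n),\qquad d_{n+1}\sigma_n=D_0,$$
and all other facets of the $\sigma_j$ lie in $B$. This has three consequences.

1. Both inclusions $B\cup D_a\subset D(K)$ are composites of horn extensions of dimension $n+2$. Attach the $\sigma_j$ in increasing order if $a=1$, and in decreasing order if $a=0$.
2. The inclusion $(K\times\Delta^1)\cup\partial D_1\subset B$ is anodyne. Apply the increasing filtration to each proper face of $K$, in order of dimension. This uses only the first item of the list and the rule for simplices containing $\top$.
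3. A stratified map from $D(K)$ to a complicial set makes the top simplex of $D_0$ thin if and only if it makes that of $D_1$ thin. Indeed, the two admissibility conditions make $d_{j-1}\sigma_j$ and $d_{j+2}\sigma_j$ thin, when they exist. Thinness extensions then transfer thinness in both directions between $d_j\sigma_j$ and $d_{j+1}\sigma_j$.

**Lifting boundaries.** Consider a lifting problem for $\partial\Delta^{n+1}\subset\Delta^{n+1}$ against $f$, with $n\ge0$. Identify $\Delta^{n+1}$ with $D_1$, and let $z$ be the given face $K\to X$.

By 2, extend the given boundary and $h$ to a map $B\to X$. By 1, extend the resulting map $B\cup D_1\to Y$ to $D(K)$. Since $h$ is constant on $K\times\{0\}$, lifting $D_0$ relative to its boundary is a lifting problem for $\partial K\subset K$ on mapping objects. It therefore has a solution. By 1, the lift on $B\cup D_0$ extends to a lift on $D(K)$. Its restriction to $D_1$ solves the original problem.

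**Reflecting thinness.** Let $\xi$ be an $(n+1)$-simplex of $X$ with $n\ge1$ and $f\xi$ thin. By 1 and 2, there is a map $D(K)\to X$ that equals $\xi$ on $D_1$. By 3, the simplex $D_0$ is thin in $Y$. The map on mapping objects reflects thinness, so $D_0$ is thin in $X$. By 3 again, $\xi$ is thin.

So $f$ lifts against all monomorphisms of scaled sets. Finally, let $\xi$ be an edge with $f\xi$ thin. By (d), $f\xi$ extends to $J$. Lifting against $\Delta^1\subset J$ shows that $\xi$ extends to $J$. Since $X$ is replete, $\xi$ is thin. ∎

## 8. Proofs of the main theorems

### Proof of Theorem A

Parts 1 and 2 were proved in Sections 4 and 6.

**Part 3.** Necessity follows from part 1 and (b). Conversely, let $X$ be replete. Choose the weak equivalence $\mathfrak CX^{sc}\to\mathcal C$ of Section 6 to be bijective on objects, by restricting a fibrant replacement to a full subcategory. By Theorem 6.1 and Proposition 7.1,
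$$\eta:X\to N^\natural\mathcal C\quad\text{is a weak equivalence.}\tag{5}$$
Both sides are fibrant and cofibrant, so it is a homotopy equivalence.

**Part 4.** If $X$ is saturated, then $H_X(x,y)$ is saturated, since $(E\star\Delta^l)\star\top=E\star\Delta^{l+1}$. If $X$ is $(n+1)$-trivial, then $H_X(x,y)$ is $n$-trivial. These properties pass to the homs of $\mathcal C$ by part 1 and (b). If the homs of $\mathcal C$ are $n$-trivial, then $N^\natural\mathcal C$ is $(n+1)$-trivial by definition.

It remains to show that $N^\natural\mathcal C$ is saturated when the homs are. Take a map $E\star\Delta^l\to N^\natural\mathcal C$, with vertices $x_0,\dots,x_m$, where $m=l+4$. By repleteness, the edges of $E$ map to equivalences, so we may assume $l\ge0$. We must show that $\{a,b\}\star\beta$ has thin image for each nonempty face $\beta$ of $\Delta^l$ and each $ab\in\{23,12,01,03\}$.

First we claim that $\iota_m$ gives a stratified map $E\star\Delta^{l-1}\to\mathcal C(x_0,x_m)$. The witnesses of its face $\alpha=(\alpha_0,\dots,\alpha_q)$ have the form
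$$\big(\min(\alpha_0,t-1),\dots,\min(\alpha_q,t-1),t\big).$$
Suppose $\alpha$ contains $\{a,a+2\}$, where $a\in\{0,1\}$, and this witness is nondegenerate. Then $t\ge a+2$, so the witness also contains $\{a,a+2\}$ and is thin. The claim follows from Lemma 3.3.

Since $\mathcal C(x_0,x_m)$ is saturated, the face $(2,\dots,m-1)$ of $\iota_m$ has thin image. This face is the flag $\iota_{m-2}$ of $\{2,3\}\star\Delta^l$, composed with the equivalences $x_0\to x_1\to x_2$. By (b), $\{2,3\}\star\Delta^l$ has thin image. The same argument applies with any nonempty face $\beta$ in place of $\Delta^l$.

The remaining cases follow successively, for all $\beta$, from thinness extensions in $N^\natural\mathcal C$.

- The image of $\{1,2,3\}\star\beta$ is now $2$-admissible with $d_1$ and $d_3$ thin. This gives $12$.
- The image of $\{0,1,2\}\star\beta$ is now $2$-admissible with $d_1$ and $d_3$ thin. This gives $01$.
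- The image of $\{0,2,3\}\star\beta$ is $1$-admissible with $d_0$ and $d_2$ thin. This gives $03$. ∎

### Proof of Theorem B

Write $\mathcal V$ as the localization at a set $I$ of monomorphisms. Define $\mathcal V^+$ as the localization of $\mathrm{Strat}$ at $\Sigma I\cup\{E\to E^\sharp\}$.

Consider mapping spaces fibrewise over pairs of vertices. The Quillen adjunction $\Sigma\dashv H$ shows that a complicial set is $\Sigma I$-local exactly when its mapping objects are $I$-local. Together with (c), this identifies the fibrant objects of $\mathcal V^+$ as stated.

For $\mathcal V=\mathrm{Strat}_n$, Theorem A shows that these are the saturated $(n+1)$-trivial complicial sets. A model structure is determined by its cofibrations and fibrant objects, so part 3 follows.

**The model structure on $\mathrm{Sc}$.** For now, define the weak equivalences to be the maps that are weak equivalences in $\mathcal V^+$. By [HTT, Proposition A.2.6.13], these and the monomorphisms define a left proper combinatorial model structure provided that:

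- the weak equivalences form a perfect class;
- they are stable under pushout along monomorphisms;
- every map with the right lifting property for all monomorphisms is a weak equivalence.

The first two conditions are inherited from $\mathcal V^+$, since $\mathrm{Sc}\subset\mathrm{Strat}$ preserves colimits.

A map as in the third condition has a section, which is an inverse up to a homotopy parametrized by $J$. So it suffices to show that $A\times J\to A$ is a weak equivalence for every scaled set $A$. The map $A\times J\to A\times J^\sharp$ is a pushout of copies of $J\to J^\sharp$, one for each vertex of $A$. By (d), it is a trivial cofibration in $\mathcal V^+$. The projection $A\times J^\sharp\to A$ is a trivial fibration. This verifies the third condition.

**Comparison with $\mathcal V^+$.** The inclusion is left Quillen and reflects weak equivalences. For fibrant $X$, the counit $X^{sc}\to X$ is a pushout of copies of $J\to J^\sharp$ by (d), so it is a weak equivalence. Thus the inclusion is a Quillen equivalence, and $X^{sc}$ is fibrant.

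Conversely, let $A$ be fibrant in $\mathrm{Sc}_{\mathcal V}$. Choose a trivial cofibration $A\to X$ in $\mathcal V^+$ with $X$ fibrant. Then $A\to X^{sc}$ is a trivial cofibration, so it has a retraction. The resulting idempotent of $X^{sc}$ preserves the thin edges of $X$ by (d). Its image is a retract $X'$ of $X$, hence fibrant in $\mathcal V^+$, and $A=(X')^{sc}$.

**Comparison with $\mathrm{Cat}_{\mathcal V}$.** The functor $\mathfrak C$ preserves cofibrations by Section 3. Let $g$ be a fibration between fibrant $\mathcal V$-categories. It is also a fibration for Verity's unlocalized structure, since the identity $\mathrm{Cat}_{\mathrm{Strat}}\to\mathrm{Cat}_{\mathcal V}$ is left Quillen.

By Propositions 3.5 and 4.2, $N^\natural g$ is a fibration in $\mathrm{Strat}$ between $\mathcal V^+$-fibrant objects. It is therefore a fibration in $\mathcal V^+$, and $Ng=(N^\natural g)^{sc}$ is a fibration in $\mathrm{Sc}_{\mathcal V}$. By (F4), $\mathfrak C\dashv N$ is a Quillen adjunction.

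The functor $N$ reflects weak equivalences between fibrant objects. Indeed, if $Ng$ is a weak equivalence, then $N^\natural g$ is a homotopy equivalence of complicial sets. So $g$ is essentially surjective, and it is a weak equivalence on homs by Proposition 3.5.

Every scaled set is weakly equivalent to $X^{sc}$ for some $\mathcal V^+$-fibrant $X$. Choose $\mathcal C$ as in (5). Its homs are weakly equivalent in $\mathrm{Strat}$ to those of $X$, so they are $\mathcal V$-fibrant. Thus $X^{sc}\to N\mathcal C$ is the derived unit, and it is a weak equivalence by (5). By [Ho, Corollary 1.3.16], $\mathfrak C\dashv N$ is a Quillen equivalence. This proves part 2.

All scaled sets are cofibrant, so $\mathfrak C$ preserves and reflects weak equivalences. This completes part 1. ∎

### A new proof of the complicial model theorem

**Corollary 8.1** (first proved by Loubaton [Lo]). For finite $n$, the model category $\mathrm{Strat}_n$ presents the $\infty$-category of $(\infty,n)$-categories.

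*Proof.* The fibrant objects of $\mathrm{Strat}_0$ are the maximally stratified Kan complexes, so it presents spaces. By Theorem B, $\mathrm{Strat}_{n+1}$ is Quillen equivalent to $\mathrm{Cat}_{\mathrm{Strat}_n}$. By Haugseng's rectification theorem [Ha], the latter presents $\infty$-categories enriched in the cartesian monoidal $\infty$-category presented by $\mathrm{Strat}_n$. Induction identifies $\mathrm{Strat}_n$ with the $n$-fold iterated enrichment of spaces, which is the $\infty$-category of $(\infty,n)$-categories. ∎
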